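\documentclass[reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\newtheorem*{rmk}{Remark}
\newtheorem*{exs}{Examples}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathfrak C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}

\title{A lamplighter alternative for subgroups of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated subgroup of Thompson's group $V$ either contains a wreath product $\Z\wr\Z$ or $(\Z/p\Z)\wr\Z$, or has a finite index subgroup that maps with finite kernel to a direct product of free groups. This determines which finitely generated groups of finite virtual cohomological dimension embed in $V$, and the same method determines the solvable ones. We also show that every free product in $V$, apart from the infinite dihedral group, has a free orbit on the Cantor set. This answers a question of C. Bleak and O. Salazar-D\'iaz, and makes the freeness problem in $V$ decidable.
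\end{abstract}

\maketitle

\section{Context and contributions}

Thompson's group $V$ consists of the homeomorphisms of the Cantor set $\C=\{0,1\}^{\N}$ that are locally given by replacing one prefix with another. It contains all finite groups and all countable free groups. The class of groups that embed in $V$ is closed under finite direct products, finite index overgroups and restricted wreath products $G\mapsto G\wr\Z$, see \cite{BMN,BCR}. The problem of determining this class goes back to G. Higman \cite{Hig}.

The known obstructions concern particular families. Higman excluded $\mathrm{GL}_3(\Z)$ and C. R\"over excluded the infinite finitely generated torsion groups \cite{Rov}. C. Bleak and O. Salazar-D\'iaz excluded $\Z^2*\Z$ \cite{BSD}, which settles the case of right-angled Artin groups \cite{CH}. N. Corwin excluded $\Z\wr\Z^2$ \cite{Cor}, and groups with distorted cyclic subgroups are excluded too \cite{BCR}. Recently J. Hyde, R. Skipper and M. Zaremsky showed that orbits of finitely generated subgroups of $V$ are quasi-trees, and used this to exclude the Stein group $F_{2,3}$ \cite{HSZ}. C. Bodart, D. D'Angeli, D. Perego and E. Rodaro characterised the finitely generated subgroups of $V$ by their actions on context-free graphs, and excluded groups of intermediate growth and the Basilica group \cite{BDPR}; see also \cite{Jas}.

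This note gives an algebraic dichotomy that holds for all finitely generated subgroups of $V$.

\begin{defn}\label{def:alt}
A \emph{lamplighter} is a group isomorphic to $\Z\wr\Z$ or to $(\Z/p\Z)\wr\Z$ for a prime $p$. A group \emph{satisfies the lamplighter alternative} if each of its finitely generated subgroups $H$ has one of the following properties.
\begin{itemize}
\item $H$ contains a lamplighter.
\item Some finite index subgroup of $H$ has a homomorphism with finite kernel to a direct product of finitely many free groups.
\end{itemize}
\end{defn}

The two properties are incompatible, because solvable subgroups of a product of free groups are abelian. For Thompson's group $F\le V$ the alternative is a theorem of V. Guba and M. Sapir \cite{GS}: every nonabelian subgroup of $F$ contains $\Z\wr\Z$.

\begin{thmA}\label{thm:alt}
Thompson's group $V$ satisfies the lamplighter alternative.
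\end{thmA}

This solves the embedding problem for a large class of groups.

\begin{corA}\label{cor:vcd}
Let $G$ be a finitely generated group that contains no lamplighter and is virtually torsion-free or residually finite. Then $G$ embeds in $V$ if and only if a finite index subgroup of $G$ embeds in a direct product of finitely many free groups. In particular, a group with a finite classifying space embeds in $V$ if and only if it is virtually a direct product of free groups.
\end{corA}

\begin{exs}
Corollary \ref{cor:vcd} applies to every finitely generated group of finite virtual cohomological dimension. This includes all finitely generated subgroups of $\mathrm{GL}_n(\overline{\mathbb Q})$, of mapping class groups and of $\mathrm{Out}(F_n)$. For instance, the fundamental group of a closed aspherical manifold embeds in $V$ only when it is virtually abelian; compare \cite[Question 4.7]{BBMZ}. Theorem \ref{thm:alt} also shows that every infinite finitely generated simple subgroup of $V$ contains a lamplighter.
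\end{exs}

Among groups that may contain lamplighters, we classify the solvable ones. Let $\cW$ be the smallest class of groups that contains the trivial group and is closed under isomorphisms, subgroups, finite direct products, finite index overgroups and $G\mapsto G\wr\Z$. The following is the counterpart for $V$ of Bleak's classification of the solvable subgroups of $F$ \cite{Ble}.

\begin{thmA}\label{thm:solv}
A finitely generated virtually solvable group embeds in $V$ if and only if it belongs to $\cW$.
\end{thmA}

Bleak and Salazar-D\'iaz asked whether every free product in $V$ comes from a ping-pong on $\C$ \cite[Question 1]{BSD}. The answer is affirmative, with no finiteness assumption on the factors.

\begin{thmA}\label{thm:free}
Let $G_1,G_2\le V$ be nontrivial subgroups with $|G_1|\ge3$ that generate their free product $\Gamma=G_1*G_2$. Then some point of $\C$ has trivial stabilizer in $\Gamma$. Consequently there are disjoint nonempty sets $P_1,P_2\subset\C$ such that $g_1P_2\subseteq P_1$ and $g_2P_1\subseteq P_2$ for all nontrivial $g_1\in G_1$ and $g_2\in G_2$.
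\end{thmA}

\begin{corA}\label{cor:dec}
There is an algorithm that decides whether given elements $a_1,\dots,a_k$ of $V$ are a basis of a free subgroup.
\end{corA}

The starting point is M. Gilabert Vio's proof of the dynamical Tits alternative for almost automorphisms of trees \cite{GV}, which extends a theorem of S. Hurtado and E. Militon on $V$ \cite{HM} and draws on \cite{LBW,LBMB}. Its idea is to consider the set $U_H$ on which every element of $H$ is elliptic. On $U_H$ the group acts as a compact group. If $U_H$ is empty, then composing large powers of finitely many elements contracts the complement of a finite set towards a finite set.

In \cite{GV} this contraction is applied to points, and it produces free subgroups. We realise it by the powers of a single element (Proposition \ref{prop:reduced}) and apply it to \emph{stabilizers}, where it produces relations. The main new step is Proposition \ref{prop:rigid}. It turns an element that is trivial near one point into an element that is trivial near all the repelling points of a minimal set. It plays the role that \'E. Ghys's description of minimal actions as finite covers of proximal ones \cite{Ghy} plays on the circle. The remaining devices are classical: commutators of elements with small support, and wreath products obtained by displacing a support, as in \cite{BS,GS}.

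\section{Preliminaries}

We set up the language of germs and quote the two facts about $V$ that the proofs need.

\subsection*{Notation}
Groups act on the left. A \emph{minimal set} is a nonempty closed invariant set in which all orbits are dense. An infinite minimal set in $\C$ has no isolated points. For a finite word $u$, the set $u\C$ is a \emph{cone} of \emph{depth} $|u|$. A point of $\C$ is \emph{rational} if it is eventually periodic, and \emph{irrational} otherwise.

\subsection*{Germs and supports}
Given $g\in V$ and $x\in\C$, there are words $u,v$ with $x\in u\C$ and $g(u\xi)=v\xi$ for all $\xi\in\C$. We say that $g$ is a \emph{prefix replacement} on $u\C$, and we set $\beta(g,x)=|v|-|u|$. The function $\beta(g,\cdot)$ is locally constant, and
\[
\beta(gh,x)=\beta(g,hx)+\beta(h,x).
\]

We say that $g$ is \emph{trivial near} a set if it fixes a neighborhood of that set pointwise. The \emph{support} $\supp g$ is the set of points near which $g$ is not trivial. It is clopen. For $H\le V$ and $Y\subseteq\C$ we write
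\[
H^0_Y=\{h\in H\mid \supp h\cap Y=\emptyset\},
\]
and $H^0_x=H^0_{\{x\}}$. If $Y$ is invariant then $H^0_Y$ is normal. On the stabilizer $H_x$, the map $\beta(\cdot,x)$ is a homomorphism to $\Z$ with kernel $H^0_x$. If $x$ is irrational then $H_x=H^0_x$.

\subsection*{Dynamics of one element}
Let $U_g$ be the set of points near which some positive power of $g$ is trivial, and put $U_H=\bigcap_{h\in H}U_h$. The set $U_H$ is $H$-invariant.

We call $g\in V$ \emph{pure} if the following conditions hold.
\begin{itemize}
\item There are finitely many $g$-periodic points in $\supp g$, and they are all fixed. We split them into the set $A_g$ where $\beta(g,\cdot)>0$ and the set $R_g$ where $\beta(g,\cdot)<0$.
\item As $m\to+\infty$, the points $g^mx$ approach $A_g$ uniformly for $x$ in compact subsets of $\supp g\setminus R_g$. Likewise $g^{-m}x$ approaches $R_g$ uniformly on compact subsets of $\supp g\setminus A_g$.
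\end{itemize}
In this case $U_g=\C\setminus\supp g$, and the positive powers of $g$ are pure with the same support. Since $g$ contracts a cone around each point of $A_g$, each forward orbit in $\supp g\setminus R_g$ converges to a single point of $A_g$. For the same reason $\beta(g^m,\cdot)\to+\infty$ uniformly on compact subsets of $\supp g\setminus R_g$.

The next statement comes from the theory of revealing pairs of M. Brin and Salazar-D\'iaz \cite{Bri,SD}; see \cite[Lemma 5.5]{HM} or \cite[Section 2]{GV}.

\begin{prop}
Every element of $V$ has a positive power that is pure.
\end{prop}

\subsection*{Orbits}
We use the following theorem only for actions with a free orbit.

\begin{thm}[{\cite[Theorem A]{HSZ}}]\label{thm:qt}
The Schreier graph of a finitely generated subgroup of $V$ on any of its orbits in $\C$ is quasi-isometric to a tree.
\end{thm}

If $H_x$ is normal in $H$, this graph is a Cayley graph of $H/H_x$. A finitely generated group quasi-isometric to a tree is virtually free \cite[Chapter 20]{DK}, so $H/H_x$ is then virtually free.

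\section{Proofs}

We begin with three ways of moving a finite set. The first is B. H. Neumann's lemma \cite{Neu}.

\begin{lem}\label{lem:move}
Let a group $G$ act on a set $X$, let $E\subseteq X$ be finite and let $F\subseteq X$. In each of the following cases there is $t\in G$ with $tE\cap F=\emptyset$.
\begin{enumerate}
\item $F$ is finite and there are no finite orbits.
\item $X$ is compact metrizable, $G$ acts by homeomorphisms, and $F$ is closed and disjoint from all minimal sets.
\item $X$ is compact metrizable, $G$ acts minimally by homeomorphisms, and $F$ is closed and nowhere dense.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), view $E$ as a point of $X^{|E|}$. Its orbit closure contains a minimal set. The coordinates of any point of this minimal set lie in minimal sets of $X$, hence in the open set $X\setminus F$.

For (3), we use induction on $|E|$, for all $F$ at once. By compactness there is a finite $T\subseteq G$ such that each point of $X$ is moved off $F$ by some element of $T$. The set $F'=\bigcup_{s\in T}s^{-1}F$ is closed and nowhere dense. Pick $x\in E$, choose $h\in G$ with $h(E\setminus\{x\})\cap F'=\emptyset$, and choose $s\in T$ with $shx\notin F$. Then $t=sh$ works.
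\end{proof}

Both parts of the next lemma are essentially known. For the first see \cite{Rov,HM,GV}, and for the second see \cite{LS}. We include a short proof.

\begin{lem}\label{lem:words}
Let $H\le V$ be finitely generated.
\begin{enumerate}
\item The set $U_H$ is clopen, and $H$ acts on it through a finite group.
\item $H$ acts faithfully on a union of finitely many orbits of irrational points.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a finite symmetric generating set. Choose $\ell\geq1$ such that each generator $s$ is a prefix replacement on all cones of depth $\ell$ and satisfies $|\beta(s,\cdot)|\le\ell$. Given a word $s_n\cdots s_1$ and $x_0\in\C$, put $x_i=s_i\cdots s_1x_0$ and $b_i=\beta(s_i\cdots s_1,x_0)$. Induction on $j$ gives the following, for $c\ge0$:
\begin{itemize}
\item[$(*)$] if $b_r\ge b_i-c$ for all $i\le r\le j$, then $s_j\cdots s_{i+1}$ is a prefix replacement on the cone of depth $\ell+c$ containing $x_i$.
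\end{itemize}
Indeed, the image of this cone at time $r$ is a cone of depth $\ell+c+b_r-b_i\ge\ell$.

(1) Let $x_0\in U_H$ and $c=\ell2^\ell$, and suppose that $b_n>c$. Consider the indices $i$ such that $b_r>b_i$ for all $i<r\le n$. The first one has $b_i\le0$, the last one is $n$, and $b_i$ increases by at most $\ell$ from each to the next. So there are more than $2^\ell$ of them, and for two of them, say $i<j$, the points $x_i$ and $x_j$ lie in the same cone $Q$ of depth $\ell$. By $(*)$, the element $h=s_j\cdots s_{i+1}$ maps $Q$ by a prefix replacement onto a proper subcone of $Q$. Hence $Q\cap U_h=\emptyset$, which contradicts $x_i\in U_H$.

Taking inverses, we get $|\beta|\le c$ on $H\times U_H$. Let $Q$ be a cone of depth $\ell+c$ that meets $U_H$. By $(*)$, each $h\in H$ maps $Q$ by a prefix replacement onto a cone of depth at most $\ell+2c$. There are finitely many such maps, so a finite index subgroup of $H$ fixes $Q$ pointwise. In particular $Q\subseteq U_H$, and (1) follows.

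(2) Fix an irrational $\xi$. Let $h=s_n\cdots s_1\neq1$ and $x_0\in\supp h$. Choose $i$ with $b_i$ minimal, and let $u\C$ be the cone of depth $\ell$ containing $x_i$. By $(*)$, the elements $s_n\cdots s_{i+1}$ and $(s_i\cdots s_1)^{-1}$ are prefix replacements on $u\C$, replacing $u$ by $v$ and by $v'$ respectively. Then $h$ replaces $v'$ by $v$, and $v\ne v'$ because $x_0\in v'\C\cap\supp h$. So $h$ moves the point $v'\xi\in Hu\xi$. The $2^\ell$ orbits $Hu\xi$ with $|u|=\ell$ therefore suffice.
\end{proof}

We now compose large powers, as in \cite{GV} and \cite[Section 5]{HM}. The point of the next lemma is that it needs no assumption on the relative position of the fixed points.

\begin{lem}\label{lem:combine}
For all $g,h\in V$ there is $f\in\langle g,h\rangle$ with $U_f\subseteq U_g\cap U_h$.
\end{lem}

\begin{proof}
We may assume that $g$ and $h$ are pure. For distinct points $a,r$ there is at most one $j$ with $g^ja=r$. So after replacing $g$ by a power we have $g^jA_h\cap R_h=\emptyset$ for all $j\ge1$.

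Let $E=\supp h$, and let $\rho\colon E\to\{1,2,\dots,\infty\}$ be the first return time of $g$ to $E$. We claim that $\rho$ is locally constant. Where $\rho$ is finite, this holds because $E$ is clopen. If $\rho(x)=\infty$, then $g^jx$ converges to a point of $A_g\setminus E$. This point lies in a cone $Q$ with $Q\cap E=\emptyset$ and $gQ\subseteq Q$, so $\rho=\infty$ near $x$. This proves the claim.

Thus the first return map $\tau$ of $g$ is continuous on a clopen set $E'\subseteq E$, and $|\beta(g^{\rho(x)},x)|\le c$ on $E'$ for some $c$. Choose clopen neighborhoods $W^+,W^-\subseteq E$ of $A_h,R_h$ with $\tau(W^+\cap E')\cap W^-=\emptyset$. Choose $m$ so large that
\[
h^m(E\setminus W^-)\subseteq W^+,\quad \beta(h^m,\cdot)>c\text{ on }E\setminus W^-,\quad \beta(h^{-m},\cdot)>c\text{ on }E\setminus W^+.
\]
Put $f=gh^m$. The first return map of $f$ to $E$ is $\tau h^m$.

Consider a periodic orbit of $\tau h^m$. If one of its points lies outside $W^-$, then so does the next one, and hence all of them do. In this case each return contributes a positive amount to $\beta$. Otherwise all its points $x$ lie in $W^-$. Then $h^mx\notin W^+$, so $\beta(h^m,x)<-c$ and each return contributes a negative amount. In both cases no positive power of $f$ is trivial near a point of the orbit.

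Hence $U_f\cap E=\emptyset$, that is, $U_f\subseteq U_h$. On the open $f$-invariant set $U_f$ we then have $f=g$, so $U_f\subseteq U_g$.
\end{proof}

\begin{defn}
An infinite finitely generated group $H\le V$ is \emph{reduced} if:
\begin{itemize}
\item there is a pure $g\in H$ whose support $X$ contains the support of every element of $H$, and
\item each minimal set of $H$ in $X$ is minimal for every finite index subgroup of $H$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:reduced}
Every infinite finitely generated $H\le V$ has a reduced normal subgroup of finite index.
\end{prop}

\begin{proof}
By Lemma \ref{lem:words}, the set $X=\C\setminus U_H$ is clopen and nonempty, and the kernel $H_1$ of the action on $U_H$ has finite index. By compactness of $X$, the set $U_H$ is the intersection of finitely many sets $U_h$. Lemma \ref{lem:combine} then gives a pure $g\in H$ with support $X$.

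Each finite index subgroup contains a power of $g$, so each of its minimal sets in $X$ meets $A_g\cup R_g$. The number of these minimal sets is thus bounded. Let $H_0\le H_1$ be a finite index normal subgroup of $H$ for which it is largest. Any finite index subgroup of $H_0$ contains a finite index subgroup $H_2$ that is normal in $H$. Each $H_0$-minimal set in $X$ is a finite disjoint union of $H_2$-minimal sets, so it is $H_2$-minimal by the choice of $H_0$. Hence $H_0$ is reduced.
\end{proof}

Whenever $H$ is reduced we fix $g$ and $X$ as in the definition, and we write $A=A_g$ and $R=R_g$. Every point of $X$ with a finite orbit is fixed by $H$. We denote by $P\subseteq A\cup R$ the set of these points.

We will use the following observation twice: \emph{if $H$ acts on a minimal set $M\subseteq X$ through an amenable group, then $M$ is a point of $P$}. Indeed, $M$ carries an invariant probability measure. By Poincar\'e recurrence for $g$ this measure is supported on the finite set $A\cup R$, so $M$ contains a finite orbit.

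\begin{lem}\label{lem:wreath}
Let $H$ be reduced, let $Y\subseteq X$ be closed and invariant, and put $\overline H=H/H^0_Y$. Suppose that some $n\in H\setminus H^0_Y$ is trivial near $(R\cup P)\cap Y$. Then $\overline H$ has the following property.
\begin{itemize}
\item[\textup{(W)}] For each finite set $S$ containing $1$ there are elements $d\ne1$ and $f$ such that $D=\langle sds^{-1}\mid s\in S\rangle$ and $f$ generate the wreath product $D\wr\langle f\rangle\cong D\wr\Z$.
\end{itemize}
\end{lem}

\begin{proof}
Lift $S$ to $H$. Lemma \ref{lem:move}(1), applied to $X\setminus P$, gives $t\in H$ such that $t(A\cup R)\cap SA\subseteq P$. Put $d=g^mng^{-m}$. The set $\supp d\cap Y=g^m(\supp n\cap Y)$ avoids $P$, and it approaches $A$ as $m\to\infty$. So for large $m$ the nonempty compact set
\[
E=\bigcup_{s\in S}s(\supp d\cap Y)
\]
avoids $t(A\cup R)$. If $f$ is a large power of $tgt^{-1}$, then the sets $f^jE$, $j\in\Z$, are pairwise disjoint.

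The group $\overline H$ acts faithfully on $\widehat Y=\bigsqcup_{x\in Y}H/H^0_x$, and $hH^0_x\mapsto hx$ is an equivariant map onto $Y$. An element fixes a point above $z\in Y$ exactly when it is trivial near $z$. So $D$ moves only points above $E$, and the translates of this set of points by the powers of $f$ are pairwise disjoint. This gives (W).
\end{proof}

\begin{lem}\label{lem:const}
Let $H\le V$ and let $M$ be a minimal set of $H$. If $H^0_x/H^0_M$ is finite for some $x\in M$, then $x\mapsto H^0_x$ is locally constant on $M$.
\end{lem}

\begin{proof}
For each $j$, the set of $x\in M$ with $[H^0_x:H^0_M]\ge j$ is open and invariant, so it is empty or equal to $M$. The index is therefore constant and finite. Coset representatives of $H^0_M$ in $H^0_x$ lie in $H^0_y$ for all $y\in M$ close to $x$. Hence $H^0_x=H^0_y$ for these $y$.
\end{proof}

The next proposition is the heart of the argument. It says that in a minimal set of pairs the first coordinate determines the second up to finite ambiguity, as far as stabilizers can see.

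\begin{prop}\label{prop:rigid}
Let $H$ be reduced and let $M\subseteq X$ be an infinite minimal set. Let $Z\subseteq M\times M$ be a minimal set for the diagonal action. Then the orbit $H^0_x\,x'$ has at most $|A|$ points for every $(x,x')\in Z$.
\end{prop}

\begin{proof}
The condition $|H^0_x\,x'|>|A|$ is open and invariant. So if the statement fails, this condition holds at every point of $Z$. Assume that it does. For $x\in M$ put
\[
Z(x)=\{x'\in M\mid(x,x')\in Z\}.
\]
This set is closed, and it is nonempty because $Z$ projects onto $M$.

We claim that if $(x,x')\in Z$ and $x,x'\notin R$, then $Z(x)$ meets $R$. The pairs $g^m(x,x')$ converge to a pair $(a,a')\in Z$ with $a,a'\in A$. By assumption there is $h\in H^0_a$ with $ha'\notin A$. Put $h_m=g^{-m}hg^m$. Since $h$ is trivial near $a$, we have $h_mx=x$ for large $m$. The points $hg^mx'$ converge to $ha'\in X\setminus A$, so a subsequence of $h_mx'$ converges to some $r\in R$. Thus $(x,r)\in Z$, which proves the claim.

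Fix $x\in M$ and $x'\in Z(x)$, and let $t\in H$. Either $x$ or $x'$ lies in $tR$, or the claim applies to $(t^{-1}x,t^{-1}x')$. In both cases the closed set $Z(x)\cup\{x\}$ meets $t(R\cap M)$. By Lemma \ref{lem:move}(3), this set has nonempty interior in $M$. Since $M$ has no isolated points, $Z(x)$ has nonempty interior as well.

It follows that $M$ is the union of the closed sets $\{x\mid O\subseteq Z(x)\}$, where $O$ ranges over a countable basis of nonempty open subsets of $M$. By Baire's theorem one of these sets has nonempty interior, so $Z$ has nonempty interior in $M\times M$. This interior is invariant and $Z$ is minimal, so $Z$ is clopen in $M\times M$.

Hence $Z$ is a finite union of products of clopen sets, and there are only finitely many sets $Z(x)$. They are permuted by $H$, so each is preserved by a finite index subgroup. Since $H$ is reduced, they all equal $M$. Thus $Z=M\times M$. But $M\times M$ is not minimal, since it properly contains the diagonal.
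\end{proof}

\begin{prop}\label{prop:small}
Let $H$ be reduced and let $M\subseteq X$ be a minimal set with $H^0_x\ne H^0_M$ for some $x\in M$. Let $J$ be a normal subgroup of $H$ with infinite image in $H/H^0_M$. Then some element of $J\setminus H^0_M$ is trivial near $R\cap M$.
\end{prop}

\begin{proof}
The set $M$ is not a point, so it is infinite. It contains points moved by $g$, so it meets both $A$ and $R$.

The group $H^0_x/H^0_M$ is infinite for every $x\in M$. Otherwise, by Lemma \ref{lem:const}, the level sets of $x\mapsto H^0_x$ would form a finite clopen partition of $M$ preserved by $H$. This partition is trivial because $H$ is reduced, so $H^0_x=H^0_M$ for all $x\in M$, contrary to the hypothesis.

Enumerate $R\cap M$ as a point of $M^k$, and let $\Omega$ be a minimal set in its orbit closure. Each coordinate projection $\Omega\to M$ is onto. Its fibers are nowhere dense, since otherwise finitely many translates of a fiber would cover $\Omega$ and $M$ would be finite. By Baire's theorem there is $y=(y_1,\dots,y_k)\in\Omega$ whose coordinates are all irrational.

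Let $H_y$ be the stabilizer of $y$. An element of $H_y$ is trivial near every $y_i$, hence near some translate of $R\cap M$. Therefore
\begin{equation}\label{eq:conj}
\text{each element of $H_y$ has a conjugate that is trivial near $R\cap M$.}
\end{equation}
The orbit closure of each pair $(y_1,y_i)$ is minimal. By Proposition \ref{prop:rigid}, the group $H_y$ has finite index in $H_{y_1}=H^0_{y_1}$. Hence $H_y\neq H^0_M$, and \eqref{eq:conj} gives $h\in H\setminus H^0_M$ that is trivial near $R\cap M$. It remains to find such an element in $J$.

Suppose that $J$ has a finite orbit in $M$, of size $q$. The set $\{x\in M\mid|Jx|\le q\}$ is closed and $H$-invariant, so it is all of $M$. Then $J\cap H_y$ has finite index in $J$, so it is not contained in $H^0_M$. We conclude by \eqref{eq:conj}.

Suppose that $J$ has no finite orbit in $M$. By Lemma \ref{lem:move}(1) there is $j\in J$ with $j(A\cap M)\cap(A\cup R)=\emptyset$. Put $h'=g^mhg^{-m}$ and $E=\supp h'\cap M$. The set $E$ is nonempty and approaches $A\cap M$ as $m\to\infty$. So for large $m$ the sets $E$, $jE$ and $R$ are pairwise disjoint. The element $(jh'j^{-1})h'^{-1}$ then lies in $J$ and is trivial near $R\cap M$. It is not in $H^0_M$, because the supports of $jh'j^{-1}$ and $h'$ meet $M$ in different sets.
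\end{proof}

\begin{prop}\label{prop:dich}
Let $H$ be reduced. Then one of the following holds.
\begin{itemize}
\item[\textup{(a)}] There are minimal sets $M_1,\dots,M_r\subseteq X$ such that $\bigcap_iH^0_{M_i}$ is finite and $H^0_x=H^0_{M_i}$ for all $i$ and all $x\in M_i$.
\item[\textup{(b)}] There is a finite normal subgroup $K$ of $H$ such that $H/K$ has property \textup{(W)}.
\end{itemize}
If $H$ is amenable and nonabelian, then \textup{(b)} holds with $K=1$.
\end{prop}

\begin{proof}
Let $N$ be the subgroup of elements that are trivial near every minimal set in $X$. Suppose that $N$ contains some $n\ne1$. By Lemma \ref{lem:move}(2), a translate of $R$ avoids $\supp n$. So a conjugate of $n$ is trivial near $R\cup P$, and Lemma \ref{lem:wreath} with $Y=X$ gives (b) with $K=1$. If $H$ is amenable, then all minimal sets in $X$ are points, so $H/N$ embeds in $\Z^P$. This proves the last assertion.

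Now suppose that $N=1$. There are finitely many minimal sets in $X$. Choose a family $M_1,\dots,M_r$ of them, minimal for inclusion, such that $K=\bigcap_iH^0_{M_i}$ is finite. Put $Y=\bigcup_iM_i$, so that $K=H^0_Y$.

If (a) fails for this family, we may assume that $H^0_x\ne H^0_{M_1}$ for some $x\in M_1$. Put $J=\bigcap_{i\ge2}H^0_{M_i}$, with $J=H$ when $r=1$. This normal subgroup is infinite, and its intersection with $H^0_{M_1}$ is finite. Proposition \ref{prop:small} gives $n\in J\setminus H^0_{M_1}$ that is trivial near $R\cap M_1$. Since $M_1\cap P=\emptyset$, the element $n$ is trivial near $(R\cup P)\cap Y$. Lemma \ref{lem:wreath} gives (b).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:alt}}]
Let $H\le V$ be finitely generated. We may assume that $H$ is infinite and, by Proposition \ref{prop:reduced}, that it is reduced.

Suppose that Proposition \ref{prop:dich}(a) holds. If $M_i$ is a point, then $H/H^0_{M_i}$ embeds in $\Z$. Otherwise $M_i$ is uncountable and contains an irrational point $x$. Then $H_x=H^0_{M_i}$, so $H/H^0_{M_i}$ is virtually free by Theorem \ref{thm:qt}. Thus $H$ maps with finite kernel to a finite product of virtually free groups, which gives the second property in Definition \ref{def:alt}.

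Suppose that (b) holds. Taking $S=\{1\}$ in (W), we see that $H/K$ contains $C\wr\Z$ for a nontrivial cyclic group $C$, and hence a lamplighter. The preimage of this lamplighter in $H$ is finitely generated, amenable and not virtually abelian. Choose a reduced subgroup of finite index in this preimage. By the last assertion of Proposition \ref{prop:dich} it has property (W), so it contains a lamplighter.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:vcd}}]
Either hypothesis on $G$ provides a finite index subgroup that meets the finite kernel in Theorem \ref{thm:alt} trivially. The converse follows from the closure properties recalled in Section 1. A group with a finite classifying space is torsion-free and does not contain $\Z^n$ for large $n$, so it contains no lamplighter. Finally, a subgroup of type $\mathrm{FP}_\infty$ of a finite product of free groups is virtually a direct product of free groups \cite{BHMS}.
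\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:solv}}]
Groups in $\cW$ embed in $V$ by the same closure properties. For the converse, by Lemma \ref{lem:words}(2) it is enough to prove the following statement by induction on $d$.

\emph{Let $H\le V$ be finitely generated and let $x$ be irrational. If the image $\overline H$ of $H$ in $\Sym(Hx)$ is solvable of derived length at most $d$, then $\overline H\in\cW$.}

This is clear if $d=0$ or if $H$ is finite. A finite index subgroup of $H$ has finitely many orbits in $Hx$, so we may assume that $H$ is reduced. We may also assume that $x\in X$. Let $Y$ be the closure of $Hx$. The group $H$ acts on $Y$ through $\overline H$, so the minimal sets in $Y$ are the points of $P\cap Y$. Put $N=H^0_{P\cap Y}$, so that $H/N$ is abelian. Call a subset of $Y$ \emph{bounded} if its closure avoids $P$.

We first show that $\Delta=Nx$ is bounded. If $\Delta=\{x\}$, this holds because the points of $P$ are rational. Otherwise let $N^{(i)}$ be the last term of the derived series of $N$ that is transitive on $\Delta$. It acts transitively, through an abelian group, on the set of $N^{(i+1)}$-orbits in $\Delta$. There are at least two of these, so some $n\in N^{(i)}$ moves all of them. Then $\Delta\subseteq\supp n\cap Y$, which is bounded. All $N$-orbits in $Hx$ are translates of $\Delta$, so they are bounded too.

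Next put $L=H_xN$. This subgroup is normal, so $L=H_zN$ for all $z\in Hx$, and $L$ preserves each $N$-orbit in $Hx$. Let $p\in P\cap Y$. An element that is trivial near $p$ fixes a point of $Hx$, so $H^0_p\le L$. If some $u\in L$ were not trivial near $p$, then $u$ or $u^{-1}$ would contract a cone around $p$, and the $N$-orbit of a point of $Hx$ in this cone would be unbounded. Hence $L=H^0_p$ for every $p\in P\cap Y$, and so $L=N$. It follows that $H_x\le N$ and that $H/N\cong\Z$. Choose $t\in H$ mapping to $1\in\Z$, and let $e\ne0$ be the image of $g$. Then
\[
Hx=\bigsqcup_{k\in\Z}t^k\Delta.
\]

Each $n\in N$ acts nontrivially on only finitely many of the sets $t^k\Delta$. To see this, let $F$ be the closure of $(\supp n\cap Y)\cup\bigcup_{0\le i<|e|}t^i\Delta$. It is a bounded subset of $Y$, so it meets no minimal set. By Lemma \ref{lem:move}(2), some conjugate $g'$ of $g$ has no fixed point in $F$. Thus $g'^kF\cap F=\emptyset$ for large $|k|$. For these $k$ and $0\le i<|e|$, the set $t^{ek+i}\Delta=g'^kt^i\Delta$ avoids $\supp n$.

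Consequently $\overline H$ embeds in $B\wr\Z$, where $B$ is the image of $N$ in $\Sym(\Delta)$. The group $N$ is generated by the conjugates of a finite set under the powers of $t$, and only finitely many of these conjugates act nontrivially on $\Delta$. They generate a finitely generated group $H_1\le V$ with $H_1x=\Delta$ and with image $B$ in $\Sym(\Delta)$. For $n\in N$ and large $k$, the commutator $nt^kn^{-1}t^{-k}$ acts on $\Delta$ as $n$ does. So $B$ is a quotient of the derived subgroup of $\overline H$, and its derived length is at most $d-1$. By induction $B\in\cW$, and hence $\overline H\in\cW$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:free}}]
Consider the action of $\Gamma$ on its Bass--Serre tree \cite{Ser}. Edge stabilizers are trivial, so a nontrivial subgroup fixes at most one vertex. The centralizer of a nontrivial element either fixes a vertex or is infinite cyclic and translates along a line. Since $|G_1|\ge3$, no finite index subgroup preserves a vertex or a line. We draw two consequences.
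\begin{itemize}
\item[(i)] In a finite index subgroup of $\Gamma$, finite normal subgroups are trivial, and any two nontrivial normal subgroups intersect nontrivially. Indeed, normal subgroups with trivial intersection commute. A nontrivial subgroup that is finite, or has nontrivial centralizer, determines a vertex or a line that its normalizer preserves.
\item[(ii)] If $D\wr\langle f\rangle\le\Gamma$ with $D\ne1$ and $f$ of infinite order, then $D$ fixes a vertex. Indeed, the centralizer of a nontrivial element of $fDf^{-1}$ contains $D$ and is not cyclic.
\end{itemize}

Assume first that $\Gamma$ is finitely generated, and let $H$ be a reduced normal subgroup of finite index. Suppose that Proposition \ref{prop:dich}(b) holds. Then $K=1$ by (i). Apply (W) to a finite generating set $S\ni1$ of $H$. By (ii), the group $D$ fixes a vertex $v$. For $s\in S$, the nontrivial element $sds^{-1}$ fixes both $v$ and $sv$, so $sv=v$. Then $H$ fixes $v$, which is impossible.

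So (a) holds, and by (i) we have $H^0_{M_i}=1$ for some $i$. For $x\in M_i$ the group $H^0_x$ is therefore trivial, and $\Gamma^0_x$ is finite. The set $\Gamma M_i$ is minimal for $\Gamma$, so by Lemma \ref{lem:const} the group $\Gamma^0_x$ has finitely many conjugates. Applying (i) to its normalizer, we get $\Gamma^0_x=1$.

In general, $\Gamma$ is a directed union of finitely generated free products $\Lambda$ that satisfy the hypotheses of the theorem. The sets $\{x\in\C\mid\Lambda^0_x=1\}$ are closed, nonempty and decreasing in $\Lambda$. Hence the closed invariant set $\{x\in\C\mid\Gamma^0_x=1\}$ is nonempty. Let $M$ be a minimal set inside it. Stabilizers of points of $M$ are cyclic and $\Gamma$ is not virtually cyclic, so $M$ is infinite. It thus contains an irrational point $x$, and $\Gamma_x=\Gamma^0_x=1$.

Finally, take for $P_i$ the set of points $\gamma x$ such that the normal form of $\gamma$ begins with a nontrivial element of $G_i$.
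\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:dec}}]
For $s\in V$, write $u\to_sv$ if $s(u\xi)=v\xi$ for all $\xi\in\C$. Let $\cL$ be the set of finite binary words $u$ that admit a path
\[
u=u_0\to_{s_1}u_1\to_{s_2}\cdots\to_{s_n}u_n=u,
\]
where $s_n\cdots s_1$ is a nonempty reduced word in the letters $a_i^{\pm1}$. A point of $\C$ has a prefix in $\cL$ exactly when some nonempty reduced word is trivial near it.

If the $a_i$ satisfy a nontrivial relation, then every point has a prefix in $\cL$. If they are a free basis, then some point has none. This follows from Theorem \ref{thm:free} when $k\ge2$, and when $k=1$ any point outside $U_{a_1}$ will do.

Each relation $\to_s$ is a computable finite union of relations of the form $\{(pw,qw)\mid w\in\{0,1\}^*\}$. So it is definable in the binary tree with successor maps $w\mapsto0w$ and $w\mapsto1w$. Reachability along reduced words can be expressed in monadic second-order logic, using one set variable for each possible last letter. By Rabin's theorem \cite{Rab}, a subset of the binary tree defined by such a formula is a regular language, and an automaton for it can be computed. Given an automaton for $\cL$, one can decide whether some infinite word has no prefix in $\cL$.
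\end{proof}

\section{Open questions}

Our results leave the embedding problem open for most groups that contain lamplighters. Here are three further questions.

\begin{qn}
Is the finite kernel in Theorem \ref{thm:alt} necessary? Equivalently, does $V$ have a finitely generated subgroup that contains no lamplighter and is not residually finite?
\end{qn}

\begin{qn}
Does every finitely generated subgroup of $V$ that satisfies a law belong to $\cW$?
\end{qn}

\begin{qn}
Lehnert's conjecture predicts that every finitely generated group with context-free co-word problem embeds in $V$, see \cite{BMN}. Do these groups satisfy the lamplighter alternative? By Theorem \ref{thm:alt}, a negative answer would disprove the conjecture.
\end{qn}

\end{document}
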